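\documentclass[a4paper,10pt,reqno]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[margin=3cm]{geometry}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\X}{\mathsf{X}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\haus}{\mathscr{H}}
\newcommand{\Li}{\mathscr{L}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
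\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\bD}{\boldsymbol{\Delta}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sD}{\mathsf{D}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{RCD spaces have a geodesic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on any $\RCD(K,N)$ space, collapsed or not, almost every tangent vector is the velocity of exactly one maximal geodesic, and that the resulting flow preserves the Liouville measure. On non-collapsed spaces without boundary the flow is complete. This extends to lower Ricci bounds the geodesic flow constructed on Alexandrov spaces by Kapovitch--Lytchak--Petrunin and Bru\`e--Mondino--Semola.

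Along almost every geodesic we also obtain a parallel frame, Jacobi fields, a curvature operator $R$ and the Bakry--\'Emery inequality
\[
\tr R+V''-\frac{(V')^2}{N-n}\ge K|\dot\gamma|^2,
\]
where $n$ is the essential dimension and $\mm=e^{-V}\haus^n$. The theorem that weakly non-collapsed spaces are non-collapsed is the case $N=n$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results and some comments}

The class of $\RCD(K,N)$ spaces, which originates in \cite{LV,St,AGS,Gig15}, consists of the metric measure spaces that behave like Riemannian manifolds with Ricci curvature at least $K$ and dimension at most $N$. It contains all Ricci limit spaces. Its calculus rests on the heat flow, Bochner's inequality and optimal transport. The tools by which Ricci curvature is introduced on a manifold have been missing: one cannot shoot a geodesic in a given direction, and there is no Jacobi equation whose trace could be estimated. The purpose of this paper is to supply them.

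Let $(\X,\sfd,\mm)$ be an $\RCD(K,N)$ space with $N<\infty$. By \cite{MN,BS,AHT} there is an integer $n\le N$, the essential dimension, such that $\X$ is $n$-rectifiable up to an $\mm$-null set and
\[
\mm=\theta\,\vol,\qquad \theta(x):=\lim_{r\to0^+}\frac{\mm(B_r(x))}{\omega_nr^n}.
\]
Here $\vol$ is the restriction of $\haus^n$ to the set of $n$-regular points where the limit exists in $(0,\infty)$. Thus $\X$ has a measurable tangent bundle $T\X$ with Euclidean fibres, and a \emph{Liouville measure} $\Li$, the product of $\vol$ with the Lebesgue measure of the fibres (Section \ref{ss:charts}). By a \emph{geodesic} we mean a locally minimizing curve of constant speed, and by a \emph{segment} a minimizing one.

\begin{question}\label{q}
Is $\Li$-almost every tangent vector the velocity of a unique geodesic? If so, does the geodesic flow preserve $\Li$, and is it defined for all times when $\X$ is non-collapsed and has no boundary?
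\end{question}

For Alexandrov spaces the existence of infinite geodesics was asked by Perelman--Petrunin \cite{PP}. Kapovitch--Lytchak--Petrunin \cite{KLP} reduced it to the vanishing of the \emph{metric measure boundary}, and asked what survives under lower Ricci bounds. Bru\`e--Mondino--Semola \cite{BMS} proved that vanishing, also for non-collapsed $\RCD$ spaces, and so settled the Alexandrov case. The reduction in \cite{KLP}, however, uses triangle comparison and the semiconcavity of the distance, and both fail under Ricci bounds. Even at a regular point of a non-collapsed Ricci limit, the angle between two geodesics need not exist \cite{CN13}. A collapsed limit need not contain any open set that is a manifold \cite{HNW}.

Our main result answers Question \ref{q}.

\begin{theorem}\label{thm:flow}
Let $(\X,\sfd,\mm)$ be an $\RCD(K,N)$ space. For $\Li$-a.e.\ $v\in T\X$ there is exactly one maximal geodesic $\gamma_v:I_v\to\X$, with $I_v\ni0$ an open interval, such that $\dot\gamma_v(0)=v$. For every $t\in\R$ the map $\Phi_t(v):=\dot\gamma_v(t)$ is, up to null sets, an $\Li$-preserving bijection from $\{v:t\in I_v\}$ onto $\{v:-t\in I_v\}$, and $\gamma_{\Phi_t(v)}=\gamma_v(t+\cdot)$.
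\end{theorem}

\begin{theorem}\label{thm:complete}
Let $(\X,\sfd,\haus^n)$ be a non-collapsed $\RCD(K,n)$ space. For $\Li$-a.e.\ $v$, either $\sup I_v=\infty$ or $\gamma_v(t)$ converges to a point of the boundary $\partial\X$ as $t\to\sup I_v$. In particular, if $\partial\X=\emptyset$, then $(\Phi_t)_{t\in\R}$ is a measure preserving flow on $(T\X,\Li)$.
\end{theorem}

Uniqueness in Theorem \ref{thm:flow} holds among all geodesics, and not merely among families with bounded compression. The invariant measure is built on $\haus^n$ and does not involve $\mm$, as must be the case already on weighted manifolds. Theorem \ref{thm:complete} combines Theorem \ref{thm:flow} with \cite{BMS}. We make no claim on where geodesics end in collapsed spaces.

\bigskip

A smooth weighted manifold $(M^n,g,e^{-V}\vol)$ is $\RCD(K,N)$ exactly when
\begin{equation}\label{eq:BEsmooth}
\mathrm{Ric}+\Hess V-\frac{\di V\otimes\di V}{N-n}\ge Kg .
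\end{equation}
This formula suggested the conjecture of De Philippis--Gigli \cite{DPG} that $\theta$ is constant when $n=N$, proved by Brena--Gigli--Honda--Zhu \cite{BGHZ} after the compact case \cite{Hon20}. Their proof has to bypass \eqref{eq:BEsmooth}, since the Ricci tensor of the metric had no meaning. We show that \eqref{eq:BEsmooth} holds on every $\RCD(K,N)$ space, along almost every geodesic.

For $\mm\otimes\mm$-a.e.\ $(x,y)$ there is a unique segment $\gamma=\gamma^{xy}:[0,1]\to\X$ from $x$ to $y$. Let $\cF$ be the space of bounded Lipschitz functions in $D(\Delta)$ with bounded Laplacian.

\begin{theorem}\label{thm:jacobi}
Let $(\X,\sfd,\mm)$ be an $\RCD(K,N)$ space of essential dimension $n$. For a.e.\ $(x,y)$ there are linear isometries $\tau_t:T_{\gamma_t}\X\to\R^n$, defined for a.e.\ $t$, and a distribution $R\in W^{-1,2}_{loc}(0,1)$ with values in symmetric matrices, with the following properties.
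\begin{enumerate}
\item The frame is parallel: given $f\in\cF$, for a.e.\ $(x,y)$ we have $(\tau\nabla f)'=\tau\Hess f(\dot\gamma,\cdot)$.
\item For a.e.\ $t$ the point $\gamma^{xy}_t$ is an approximately differentiable function of $(x,y)$. The fields $J(t)=\tau_t(\partial_y\gamma_t\,\xi+\partial_x\gamma_t\,\bar\xi)$, with $\xi\in T_y\X$ and $\bar\xi\in T_x\X$, are exactly the $W^{1,2}_{loc}$ solutions of
\[
J''+RJ=0 .
\]
\item The function $V(t):=-\log\theta(\gamma_t)$ belongs to $W^{1,2}(0,1)$. If $N>n$, then
\begin{equation}\label{eq:BE}
\tr R+V''-\frac{(V')^2}{N-n}\ge K\sfd^2(x,y)
\end{equation}
in the sense of distributions. If $N=n$, then $V$ is constant and $\tr R\ge K\sfd^2(x,y)$.
\end{enumerate}
\end{theorem}

We recall the closest earlier results. A weak second order structure on Ricci limits is due to Honda \cite{Hon14}, and the second order calculus on $\RCD$ spaces to Gigli \cite{Gig18}. Estimates on the distance between nearby geodesics or flow lines were developed by Colding--Naber \cite{CN12}, Bru\`e--Semola \cite{BS}, Deng \cite{Deng} and Bru\`e--Deng--Semola \cite{BDS}. Caputo--Gigli--Pasqualetto \cite{CGP} constructed parallel transport along flows of Sobolev vector fields in the non-collapsed case.

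More recently, Brena--Gennaioli \cite{BG} proved Honda's conjecture that $\mm=\haus^n$ implies $\RCD(K,n)$. Ren \cite{Ren} identified $\Delta f-\tr\Hess f$ with the distributional derivative of $\log\theta$ along $\nabla f$; Proposition \ref{prop:drift} is a form of this identity, with a different proof. Bi-Lipschitz charts at regular points of non-collapsed spaces were obtained in \cite{OA}. To our knowledge, none of these works addresses the initial value problem for geodesics or the Jacobi equation.

\subsection{Strategy of the proof}

Put $c:=\frac12\sfd^2$. On a manifold, $\log_xy=-\nabla_xc(x,y)$ is the initial velocity of $\gamma^{xy}$, and the Jacobian of $y\mapsto\log_xy$ is $\cJ(x,y)=|\det\partial_x\partial_yc|$. Liouville's theorem amounts to the symmetry of $\cJ$ in $x$ and $y$. So we need second derivatives of $c$ that commute. They come from the Laplacian comparison on $\X\times\X$ and from the following substitute for Alexandrov's theorem, whose Euclidean version goes back to Calder\'on--Zygmund \cite{CZ}.

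\begin{theorem}\label{thm:lusin}
Let $f$ be a locally Lipschitz function on an $\RCD(K,N)$ space whose Laplacian is a Radon measure. Then the space is covered, up to a null set, by countably many Borel sets on each of which $f$ is a $C^2$ function of the coordinates of a chart.
\end{theorem}

The real difficulty is that $\log_x$ might be degenerate, or not injective, or miss a positive fraction of the directions. We treat the three problems together.

We first compare $c$, on a small ball, with $\frac12|u(x)-u(y)|^2$, where $u$ is a chart. We show that the Laplacian of the difference is small in total variation. In a collapsed space this is not automatic, because the Laplacian comparison only gives $\Delta_yc\lesssim N$, while we need $\Delta_yc\lesssim n$. The gain comes from a Riccati inequality along geodesics that keeps the Hessian and the drift terms (Proposition \ref{prop:riccati}). The outcome is a Euclidean second order expansion of $c$ at scale $r$, with error $r^\kappa$, outside a set of pairs of relative measure $r^\kappa$.

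The Riccati inequality also shows that contracting a family of geodesics by a factor $t$ reduces its measure by no more than a multiple of $t^n$, rather than $t^N$. By the Borel--Cantelli lemma, almost every geodesic then avoids the exceptional pairs at all small dyadic scales. A mean value argument extends the expansion to an arbitrary competing geodesic, and the errors are summable. This gives Theorem \ref{thm:flow}.

Once $\partial_x\partial_yc$ is invertible, $\gamma^{xy}_t$ can be differentiated in $x$ and $y$. The Jacobi equation follows from the first variation of the distance between nearby geodesics and from the Hamilton--Jacobi equation.

\subsection{Applications}

Theorem \ref{thm:jacobi} contains the main result of \cite{BGHZ}, which is not used in its proof.

\begin{corollary}\label{cor:DPG}
If $n=N$, then $\mm$ is a constant multiple of $\haus^N$.
\end{corollary}

The next consequence is Bishop's inequality in the \emph{essential} dimension. For smooth weighted manifolds, estimates of this type are known; see for instance \cite{Yang}.

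\begin{corollary}\label{cor:bishop}
For a.e.\ $x$ and every $r>0$,
\[
\theta(x)\int_{B_r(x)}\exp\Big(\frac K6\sfd^2(x,y)-2\int_0^1\log\theta(\gamma^{xy}_t)\,\di t\Big)\,\di\mm(y)\le\omega_nr^n .
\]
\end{corollary}

The behaviour found in \cite{CN13} is confined to a null set of points, simultaneously for all geodesics.

\begin{corollary}\label{cor:vel}
For a.e.\ $x$, every segment issuing from $x$ has a velocity in $T_x\X$.
\end{corollary}

Finally, Theorem \ref{thm:complete} and Poincar\'e's recurrence theorem show that on a compact non-collapsed space without boundary, for instance a non-collapsed limit of closed manifolds of bounded diameter, almost every geodesic is infinite and recurrent.

\section{Preliminaries}

Throughout, $(\X,\sfd,\mm)$ is an $\RCD(K,N)$ space with full support, not reduced to a point, of essential dimension $n$. Since $N$ can always be increased, we assume $N>n$ unless otherwise stated. Pairs of points are measured with $\mm^2:=\mm\otimes\mm$. We write $\sfd_x:=\sfd(x,\cdot)$ and $c_x:=c(x,\cdot)$. The constant $C$ may change from line to line.

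\subsection{Calculus and heat flow}

The space is proper and locally doubling, and it supports a local $(1,1)$-Poincar\'e inequality. In particular the Lebesgue differentiation theorem and the weak $(1,1)$ maximal inequality hold. If $z$ is a density point of a set, every point of $B_r(z)$ is within distance $o(r)$ of that set.

We use the calculus of \cite{Gig18} and denote by $\bD$ the measure-valued Laplacian \cite{Gig15}. Every $h\in D(\Delta)$ has a Hessian, with
\begin{equation}\label{eq:hessL2}
\|\Hess h\|_2^2\le\|\Delta h\|_2^2+|K|\,\|\nabla h\|_2^2 .
\end{equation}
The Hessian obeys the Leibniz and chain rules, and $\Hess h=\Hess h'$ a.e.\ on $\{h=h'\}$. For $f,h\in\cF$ the functions $\langle\nabla f,\nabla h\rangle$ and $|\nabla h|$ are in $H^{1,2}$, and $|\nabla|\nabla h||\le|\Hess h|$ \cite{DGP}. For $r\le R$ there are \emph{good cut-off functions} $\chi\in\cF$, equal to $1$ on $B_r(x)$ and supported in $B_{2r}(x)$, with $r|\nabla\chi|+r^2|\Delta\chi|\le C(K,N,R)$ \cite{MN}.

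The product $\X\times\X$ is $\RCD(K,2N)$ \cite{EKS}, of essential dimension $2n$. Its gradient, Laplacian and Hessian are related to those of the factors as in the smooth case \cite{GR}.

Let $P_s$ be the heat flow. We use the two-sided Gaussian bounds \cite{JLZ}, the parabolic Harnack inequality \cite{Jiang}, and the estimates $|\nabla P_sf|^2\le Cs^{-1}P_s(f^2)$ and $|\nabla P_sf|^2\le CP_s|\nabla f|^2$ for $s\le1$. Put
\[
\sQ(h):=|\Hess h|^2+\frac{(\Delta h-\tr\Hess h)^2}{N-n}.
\]
Han's improved Bochner inequality \cite{Han} states that $\mathbf\Gamma_2(h)\ge(\sQ(h)+K|\nabla h|^2)\mm$ for test functions. Differentiating $r\mapsto P_r|\nabla P_{s-r}f|^2$ as usual, it gives for bounded Lipschitz $f\in H^{1,2}$
\begin{equation}\label{eq:han}
|\nabla P_sf|^2+2\int_0^sP_r\big(\sQ(P_{s-r}f)+K|\nabla P_{s-r}f|^2\big)\,\di r\le P_s|\nabla f|^2\qquad\text{a.e.}
\end{equation}

We shall also use a mean value inequality. Let $w\ge0$ be $\Lambda$-Lipschitz on $B_{3R}(p)$, with $\bD w\le\Lambda\mm$ there and $w(p)=0$. Then
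\begin{equation}\label{eq:mv}
\fint_{B_r(p)}w\,\di\mm\le C(K,N,R,\Lambda)\,r^2\qquad\forall r\le R .
\end{equation}
Indeed, a good cut-off function satisfies $\bD(\chi w)\le C\mm$, so $P_{r^2}(\chi w)(p)\le Cr^2$, and the Gaussian lower bound applies.

\subsection{Charts and the tangent bundle}\label{ss:charts}

By \cite{BPS}, together with \cite{Ch,Kir,AHT}, $\X$ is covered up to a null set by countably many disjoint bounded Borel sets $E$, each equipped with a map $u\in\cF^n$ that is bi-Lipschitz on $E$. (Multiply the harmonic charts of \cite{BPS} by good cut-off functions.) We call $(E,u)$ a \emph{chart}. Let $\sg:=(\langle\nabla u_i,\nabla u_j\rangle)_{ij}$. After subdividing and discarding null sets, there is a constant $C_E$ such that for every $x\in E$:
\begin{itemize}
\item $x$ is a density point of $E$ and a Lebesgue point of $\sg$, and $C_E^{-1}\le\sg(x)\le C_E$;
\item for $r\le1$ we have $C_E^{-1}r^n\le\mm(B_r(x))\le C_Er^n$ and $\fint_{B_r(x)}|\Hess u|\le C_E$;
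\item $u-u(x)$ is an $o(r)$-Gromov--Hausdorff approximation from $B_r(x)$ to the $r$-ball of $T_x\X:=(\R^n,\sg(x)^{-1})$.
\end{itemize}
Moreover $u$ maps $\vol|_E$ to $(\det\sg)^{-1/2}$ times the Lebesgue measure on $u(E)$. The tangent bundle $T\X$ is the union of the sets $E\times\R^n$, and its measurable sections form the tangent module. In the cotangent coordinates $(u,p)$ the Liouville measure is $\di u\,\di p$. Up to null sets nothing depends on the choice of the charts. On $\X\times\X$ we use product charts.

Lipschitz functions are differentiable a.e.\ with respect to the charts. A curve has \emph{velocity} $v\in T_x\X$ at a time when it passes through $x\in E$ if its image under $u$ has derivative $v$. Blow-ups of segments are straight lines. Hence a geodesic that has a one-sided velocity at an interior time has a two-sided one.

A map defined a.e.\ is of \emph{Lusin class $C^k$} if its domain is covered, up to a null set, by countably many Borel \emph{pieces} on each of which it reads in coordinates as the restriction of a $C^k$ map. Its derivatives, taken at density points of the pieces, are well defined a.e. If $f=\phi\circ u$ on a piece, with $\phi\in C^2$, we put there
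\begin{equation}\label{eq:hesscoord}
\Hess f:=\sum_{i,j}\partial_{ij}\phi\,\di u_i\otimes\di u_j+\sum_i\partial_i\phi\,\Hess u_i .
\end{equation}
By locality and the chain rule, this agrees with $\Hess h$ a.e.\ on $\{f=h\}$ for every $h\in D(\Delta)$.

\subsection{Segments}

By \cite{Deng} segments do not branch. So every geodesic has a unique maximal extension, and a proper subarc of a segment is the only segment between its endpoints.

Fix $x$. By \cite{CM},
\begin{equation}\label{eq:polar}
\mm=\int\alpha_\#(\rho_\alpha\,\di s)\,\di\mathfrak q(\alpha),
\end{equation}
where $\alpha$ ranges over the maximal unit speed minimizing curves issuing from $x$, and $\log\rho_\alpha$ is finite and locally semiconcave in the interior of the domain of $\alpha$. On $\X\setminus\{x\}$, the absolutely continuous part of $\bD\sfd_x$ has density $(\log\rho_\alpha)'$. We have $\bD c_x\le(N+C\sfd_x^2)\mm$, and for any closed set $S$ the Laplacian of $\sfd(\cdot,S)$ is locally bounded above outside $S$.

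For a.e.\ $y$ write $\gamma=\gamma^{xy}$ and $\ell=\sfd(x,y)$. The Jacobian with respect to $\mm$ of the injective map $y\mapsto\gamma_t$ is
\begin{equation}\label{eq:j}
j(t)=t\,\frac{\rho_\alpha(t\ell)}{\rho_\alpha(\ell)}\ge\frac{t^N}{C(K,N,R)}\qquad\text{for }\ell\le R .
\end{equation}
The absolutely continuous part of $\bD c_x$ has density $t(\log j)'(t)$ at $\gamma_t$.

\begin{lemma}\label{lem:null}
Let $0\le s<t\le1$. The pairs $(\gamma_s,\gamma_t)$, as $\gamma$ ranges over a family of segments on $[0,1]$, form a null set if and only if the pairs $(\gamma_0,\gamma_1)$ do. For a.e.\ $(x,y)$ the segment $\gamma^{xy}$ extends as a segment beyond both endpoints.
\end{lemma}

\begin{proof}
For $s=0$ the first claim follows from \eqref{eq:polar}, the positivity of $\rho_\alpha$ and Fubini's theorem. In general, apply this case once from each end. By \eqref{eq:polar}, a.e.\ segment extends beyond $y$, say by a rational factor. By the first claim and symmetry, a.e.\ such extension extends beyond $x$.
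\end{proof}

Thus any property of almost all pairs is inherited by $(\gamma_s,\gamma_t)$ for fixed $s,t$, and also for a.e.\ $s,t$. We use this without further mention.

If $c(\cdot,y)$ is differentiable at $x$, then equality in the Cauchy--Schwarz inequality forces every segment from $x$ to $y$ to have initial velocity
\[
\log_xy:=-\nabla_xc(x,y).
\]

Applying \eqref{eq:j} to the half of a segment far from the centre of the contraction gives the segment inequality. For $\psi\ge0$, balls $B$ of bounded radius and $r\le1$,
\begin{equation}\label{eq:seg}
\int_{B\times B}\int_0^1\psi(\gamma^{xy}_t)\,\di t\,\di\mm^2\le C\mm(B)\int_{2B}\psi\,\di\mm,\qquad
\iint_0^1\psi(\gamma^{xy}_t)\,\di t\,\di\MM_r\le C\int\psi\,\di\mm,
\end{equation}
where $\MM_r$ is the measure on pairs with density $1_{\{\sfd(x,y)<r\}}/\mm(B_r(x))$.

Finally, for $h\in\cF$ and a.e.\ $(x,y)$,
\begin{equation}\label{eq:GT}
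h\circ\gamma\in W^{2,1}(0,1),\qquad(h\circ\gamma)''=\Hess h(\dot\gamma,\dot\gamma).
\end{equation}
This is the second order differentiation formula of Gigli--Tamanini \cite{GT} for optimal plans with bounded densities and supports. One applies it to contractions towards $x$ on $[\frac13,1]$ and towards $y$ on $[0,\frac23]$, as in \cite{Deng}.

\section{Second order behaviour of the distance}

\subsection{A Lusin-type theorem}

The results of this subsection will also be applied to $\X\times\X$. The first is a truncation of the Laplacian, in the spirit of \cite{BSt} and of the Lewy--Stampacchia inequality of \cite{GM}.

\begin{lemma}\label{lem:trunc}
Let $f$ be Lipschitz with compact support. Assume that $\mu:=f\mm-\bD f$ is a finite measure, and let $\lambda>0$. There is a $C\lambda$-Lipschitz $h\in\cF$ with
\[
\mm(\{h\ne f\})\le\|\mu\|/\lambda,\qquad\|\Hess h\|_2^2\le C\lambda\|\mu\|,
\]
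where $C=C(K)$. If moreover $\mu\ge-\lambda\mm$, and $f^-\le f$ is Lipschitz with compact support and satisfies $f^-\mm-\bD f^-\le\lambda\mm$, then $f^-\le h\le f$.
\end{lemma}

\begin{proof}
Let $\beta_\eps(t):=\max\{-1,\min\{1,t/\eps\}\}$. By convex minimization there is $w_\eps\in H^{1,2}$ with
\[
\langle w_\eps,\phi\rangle_{H^{1,2}}+\lambda\int\beta_\eps(w_\eps)\phi\,\di\mm=\langle f,\phi\rangle_{H^{1,2}}\qquad\forall\phi\in H^{1,2}.
\]
Taking $\phi=w_\eps$ bounds $w_\eps$ in $H^{1,2}$. Taking $\phi=\beta_\delta(w_\eps)$ and letting $\delta\to0$ gives $\lambda\|\beta_\eps(w_\eps)\|_1\le\|\mu\|$. Along a sequence $\eps\to0$, we have $w_\eps\to w$ weakly and a.e., and $\beta_\eps(w_\eps)\to\omega$ weakly in $L^2$. The function $h:=f-w$ satisfies
\[
h-\Delta h=\lambda\omega,\qquad|\omega|\le1,\qquad\omega=\operatorname{sign}(f-h)\text{ on }\{f\ne h\},\qquad\lambda\|\omega\|_1\le\|\mu\| .
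\]
Since $h=\lambda\int_0^\infty e^{-s}P_s\omega\,\di s$, it is bounded by $\lambda$ and $C\lambda$-Lipschitz. The two estimates follow from $\|\lambda\omega\|_2^2\le\lambda\|\mu\|$ and \eqref{eq:hessL2}.

For the last claim let $\phi:=(h-f)^+$. Then $\langle h,\phi\rangle_{H^{1,2}}=-\lambda\int\phi\le\langle f,\phi\rangle_{H^{1,2}}$, so $\phi=0$. Similarly $\phi:=(f^--h)^+$ satisfies $\langle h,\phi\rangle_{H^{1,2}}=\lambda\int\phi\ge\langle f^-,\phi\rangle_{H^{1,2}}$, so it vanishes.
\end{proof}

\begin{lemma}\label{lem:taylor}
Let $h,u_1,\dots,u_n\in\cF$ be $\Lambda$-Lipschitz, let $\sg$ be the Gram matrix of $u$, and write $\di h=\xi\cdot\di u$ where $\sg$ is invertible. There are $\eps_0,C>0$, depending only on $K,N,\Lambda$, with the following property. Given $r_0\le10$ and $\eps>0$, let $G$ be the set of points $p$ such that
\[
\fint_{B_r(p)}\big(|\sg-I|+r|\Hess u|\big)\le\eps_0,\qquad\fint_{B_r(p)}\big(|\Hess h|+|\Hess u|\big)\le\eps\qquad\forall r\le8r_0 .
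\]
After removing a null set from $G$, for $p\in G$ and $r:=\sfd(p,q)\le r_0$ we have
\begin{equation}\label{eq:bilip}
r\le2|u(q)-u(p)| ,
\end{equation}
and, if also $q\in G$,
\begin{equation}\label{eq:taylor}
|\xi(q)-\xi(p)|\le C\eps r,\qquad\big|h(q)-h(p)-\xi(p)\cdot(u(q)-u(p))\big|\le C\eps r^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta\in(0,1)$. By \eqref{eq:seg} and doubling there are $p'\in B_{\eta r}(p)$ and $q'\in B_{\eta r}(q)$ for which \eqref{eq:GT} holds for $u$ and
\[
|\sg(p')-I|+r\int_0^1|\Hess u|(\gamma^{p'q'}_t)\,\di t\le C(\eta)\eps_0 .
\]
As $T_{p'}\X$ has dimension $n$, the differential $\di u$ is almost an isometry there. Hence $|u(q')-u(p')|\ge(1-C(\eta)\eps_0)\sfd(p',q')$. Choosing first $\eta$ and then $\eps_0$ gives \eqref{eq:bilip}.

We may assume that the points of $G$ are Lebesgue points of $\sg$, $\langle\nabla h,\nabla u_i\rangle$ and $|\nabla h|^2$, and that $|\nabla h|^2=\xi\cdot\sg\,\xi$ on $G$. Put $a_p:=h(p)+\xi(p)\cdot(u-u(p))$ and $\psi:=|\nabla(h-a_p)|$. Then $|\xi(p)|\le C$, the function $\psi$ has Lebesgue value $0$ at $p$, and $|\nabla\psi|\le C(|\Hess h|+|\Hess u|)$. Sum the Poincar\'e inequality over dyadic balls, first for $\psi$ and then for $h-a_p$. This gives, for $s\le2r_0$,
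\[
\fint_{B_s(p)}|\nabla(h-a_p)|\le C\eps s,\qquad\fint_{B_s(p)}|h-a_p|\le C\eps s^2 .
\]
The same holds at $q$. So on $B_r(p)\subset B_{2r}(q)$ the averages of $|\nabla(a_p-a_q)|$ and of $|a_p-a_q|$ are at most $C\eps r$ and $C\eps r^2$. The first bound gives the estimate on $\xi$, because $\sg$ is close to $I$ on average. Then $a_p-a_q$ is $C\eps r$-Lipschitz, and the second bound gives $|a_p(q)-a_q(q)|\le C\eps r^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lusin}]
After multiplying by a good cut-off function and applying Lemma \ref{lem:trunc} with $\lambda\to\infty$, we may assume $f\in\cF$. Let $(E,u)$ be a chart. Almost every point of $E$ lies in the set $G$ of Lemma \ref{lem:taylor} for $h=f$, some rational $r_0,\eps$, and $u$ replaced by $Lu$ with $L$ an invertible rational matrix. (Multiplying $f$ by a small constant, we may assume that its Lipschitz constant is at most $1$; that of $Lu$ is bounded in terms of the chart.) By \eqref{eq:taylor} and Whitney's extension theorem, on subsets of $E\cap G$ of small diameter $f$ is a $C^{1,1}$ function of $u$. A $C^{1,1}$ function agrees with a $C^2$ function outside a set of arbitrarily small measure \cite[3.1.15]{Fed}.
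\end{proof}

Since $\bD c$ is locally bounded above on $\X\times\X$, the function $c$ is of Lusin class $C^2$. Its mixed derivative $c_{xy}$ is a bilinear form on $T_x\X\times T_y\X$, and we set
\[
\cJ(x,y):=|\det c_{xy}|,
\]
computed in orthonormal bases. As $c$ is symmetric and mixed partial derivatives of $C^2$ functions commute,
\begin{equation}\label{eq:sym}
\cJ(x,y)=\cJ(y,x)\qquad\text{for a.e.\ }(x,y).
\end{equation}

\subsection{Short segments and the drift}

For a.e.\ $(p,q)$ and $h\in\cF$ put
\[
\nu:=\frac{\log_pq}{\sfd(p,q)},\qquad k_h(p,q):=\frac{\langle\nabla h(p),\nabla_pc\rangle+\langle\nabla h(q),\nabla_qc\rangle}{\sfd^2(p,q)} .
\]
Thus $k_h$ is the rate of change of $\log\sfd(p,q)$ when both points move along $\nabla h$.

\begin{lemma}\label{lem:short}
Let $f\in H^{1,2}$ and $h\in\cF$. As $r\to0$,
\[
\Big\|\frac{f(q)-f(p)}{\sfd(p,q)}-\di f_p(\nu)\Big\|_{L^2(\MM_r)}+\big\|k_h-\Hess h_p(\nu,\nu)\big\|_{L^2(\MM_r)}\to0 .
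\]
\end{lemma}

\begin{proof}
For a covariant $L^2$ tensor $T$ of order one or two, let $D_T(p,q)$ be the mean value of $T$ on the unit tangent vector of $\gamma^{pq}$, minus its value on $\nu$. The two functions in the statement are $D_{\di f}$ and, by \eqref{eq:GT}, $D_{\Hess h}$. By \eqref{eq:seg} we have $\|D_T\|_{L^2(\MM_r)}\le C\|T\|_2$. So it suffices to treat $T=f_0\,\di f_1$ and $T=f_0\,\di f_1\otimes\di f_2$ with $f_i\in\cF$, since these span dense subspaces. For them \eqref{eq:GT} gives
\[
|D_T|\le Cr\int_0^1\Big(|\nabla f_0|+\sum_{i\ge1}|\Hess f_i|\Big)(\gamma^{pq}_t)\,\di t,
\]
and \eqref{eq:seg} concludes.
\end{proof}

Let $\sv_r(p):=\int(1-r^{-2}\sfd_p^2)^+\,\di\mm$. This function is locally Lipschitz and comparable to $\mm(B_r(p))$. Moreover $r^{-n}\sv_r\to\frac{2\omega_n}{n+2}\theta$ wherever the limit defining $\theta$ exists.

\begin{proposition}\label{prop:drift}
There is a measurable vector field $Z$ such that, for every $h\in\cF$,
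\[
\Delta h-\tr\Hess h=\di h(Z)=\lim_{r\to0}\di h(\nabla\log\sv_r)\qquad\text{in }L^2(\mm).
\]
\end{proposition}

\begin{proof}
Differentiate under the integral sign, insert the definition of $k_h$ and integrate by parts in $q$. For a.e.\ $p$ this gives
\[
\di h(\nabla\sv_r)(p)=\int(1-r^{-2}\sfd_p^2)^+\Delta h\,\di\mm-\frac2{r^2}\int_{B_r(p)}\sfd_p^2\,k_h(p,\cdot)\,\di\mm .
\]
Divide by $\sv_r(p)$. The first term tends to $\Delta h$ in $L^2$. By Lemma \ref{lem:short}, the second integral term differs by $o(1)$ in $L^2$ from the pairing of $\Hess h_p$ with the bounded tensor
\[
\frac2{r^2\sv_r(p)}\int_{B_r(p)}\log_pq\otimes\log_pq\,\di\mm(q).
\]
By Lemma \ref{lem:short} applied to the coordinates, we may replace $\log_pq$ by $u(q)-u(p)$ with an error that tends to $0$ locally in measure. The tensor then converges a.e.\ to its Euclidean value, the identity. This proves that $\di h(\nabla\log\sv_r)\to\Delta h-\tr\Hess h$. Taking for $h$ the coordinates of the charts, we see that $\nabla\log\sv_r$ converges locally in measure. We call its limit $Z$.
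\end{proof}

\subsection{The Riccati inequality}

Fix $x\in\X$ and $0<2\delta<L$ such that $S:=\{\sfd_x=L\}$ is not empty. Let
\begin{equation}\label{eq:T}
\cT:=\{\sfd_x+\sfd(\cdot,S)=L,\ \delta\le\sfd_x\le L-\delta\},\qquad f:=\min\{\sfd_x-L,0\}.
\end{equation}
The compact set $\cT$ is the union of the arcs $\alpha([\delta,L-\delta])$ of the curves in \eqref{eq:polar} that reach $S$. For a.e.\ $y$ and every $t_0>0$, the arc $\gamma^{xy}([t_0,1])$ lies in one of these sets, with $\delta$ and $L$ rational.

\begin{lemma}\label{lem:calib}
There is $h\in\cF$ with $h=f$ on $\cT$ such that, for a.e.\ $z=\alpha(s)\in\cT$,
\begin{equation}\label{eq:or2}
\fint_{B_r(z)}|f-h|=o(r^2),\qquad\Delta h(z)=(\log\rho_\alpha)'(s).
\end{equation}
\end{lemma}

\begin{proof}
Take $\chi\in\cF$ with $0\le\chi\le1$, equal to $1$ near $\cT$ and compactly supported in $\{0<\sfd_x<L\}$. By the Laplacian comparison, Lemma \ref{lem:trunc} applies with large $\lambda$ to $\chi f$ and $f^-:=-\chi\sfd(\cdot,S)$. It gives $h\in\cF$ between these two functions, so $h=f$ on $\cT$.

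Near $\cT$ the function $w:=f-h$ is nonnegative and $\bD w\le C\mm$. By \eqref{eq:mv}, its average on $B_r(z')$ is at most $Cr^2$ for $z'\in\cT$ and small $r$. Let $z$ be a density point of $\cT$ and $\eta>0$. For small $r$, the ball $B_r(z)$ is covered with bounded overlap by balls of radius $\eta r$ centred in $\cT$. Hence $\fint_{B_r(z)}w\le C\eta^2r^2$, which is the first claim.

For good cut-off functions $\chi_r$ at $z$ it follows that $\int\chi_r\,\di\bD w=\int w\Delta\chi_r\,\di\mm=o(\mm(B_r(z)))$. So the absolutely continuous part of $\bD w$ vanishes a.e.\ on $\cT$, which is the second claim.
\end{proof}

For a.e.\ $(x,y)$ and a.e.\ $t$ define
\[
A(t):=t^{-1}\Hess c_x(\gamma_t),\qquad V(t):=-\log\theta(\gamma_t).
\]

\begin{proposition}\label{prop:riccati}
For a.e.\ $(x,y)$ the function $V$ agrees a.e., and at $t=0,1$, with a continuous function in $W^{1,2}(0,1)$, and $V'=-\langle Z,\dot\gamma\rangle$. Moreover $|A|\in L^2_{loc}((0,1])$, and in the sense of distributions
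\begin{equation}\label{eq:riccati}
(\log j)'=\tr A-V',\qquad(\log j)''\le-|A|^2-\frac{(V')^2}{N-n}-K\ell^2 .
\end{equation}
\end{proposition}

\begin{proof}
Fix $x$, and let $\cT,f,h$ be as above. Along a.e.\ arc of $\cT$ we have $(\log\sv_r\circ\alpha)'=\di h(\nabla\log\sv_r)$. By Proposition \ref{prop:drift}, along a sequence $r_k\to0$ these derivatives converge to $\di h(Z)$ in $L^2(\di s)$ on a.e.\ arc. Hence
\begin{equation}\label{eq:unif}
\log(r_k^{-n}\sv_{r_k})\circ\alpha\quad\text{converges in }W^{1,2}(\delta,L-\delta),\text{ and so uniformly.}
\end{equation}
Up to an additive constant, the limit equals $\log\theta$ wherever $\theta$ is defined. This proves the claims on $V$ near $(0,1]$. Exchanging $x$ and $y$ proves them near $0$.

Since $|\nabla h|=1$ on $\cT$, we have $\Hess h(\nabla h,\cdot)=0$ a.e.\ there. So
\[
A=\ell\Hess h+t^{-1}\di h\otimes\di h,\qquad|A|^2=\ell^2|\Hess h|^2+t^{-2}.
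\]
Also $(\log j)'=t^{-1}+\ell\Delta h$ by \eqref{eq:or2}. Proposition \ref{prop:drift} now gives the first formula in \eqref{eq:riccati}. The second one reduces to
\begin{equation}\label{eq:ricch}
(\Delta h\circ\alpha)'\le-(\sQ(h)+K)\circ\alpha\qquad\text{on a.e.\ arc of }\cT .
\end{equation}
We prove this by parabolic approximation, a method going back to \cite{CN12}. Put
\[
D_s:=\frac1s\int_0^sP_r\big(\sQ(P_{s-r}f)+K|\nabla P_{s-r}f|^2\big)\,\di r\ge-C .
\]
As $|\nabla f|\le1$, inequality \eqref{eq:han} gives $|\nabla P_sf|\le\frac12(1+|\nabla P_sf|^2)\le1-sD_s$. Since $(f\circ\alpha)'=1$,
\begin{equation}\label{eq:presc}
\Big(\frac{P_sf-f}s\circ\alpha\Big)'\le-D_s\circ\alpha .
\end{equation}
Let $w:=f-h$. By \eqref{eq:or2} and the Gaussian upper bound, $P_s|w|(z)=o(s)$ for a.e.\ $z\in\cT$. Therefore $(P_sf-f)/s\to\Delta h$ a.e.\ on $\cT$. By Fatou's lemma, \eqref{eq:ricch} follows from \eqref{eq:presc} once we show that, along a sequence $s\to0$,
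\begin{equation}\label{eq:liminf}
\liminf D_s\ge\sQ(h)+K\qquad\text{a.e.\ on }\cT .
\end{equation}

The term of $D_s$ containing $K$ tends to $K|\nabla f|^2$ in $L^1$. For $\eta\in(0,1)$ consider the pointwise seminorms
\[
N_s(\phi):=\Big(\frac1s\int_0^{(1-\eta)s}P_r\sQ(P_{s-r}\phi)\,\di r\Big)^{1/2}.
\]
Since $P_sh\to h$ in the graph norm of $\Delta$, we have $N_s(h)^2\to(1-\eta)\sQ(h)$ in $L^1$. Next apply \eqref{eq:han} to $P_{\eta s}w$ for the time $(1-\eta)s$, and use the gradient estimates for the heat flow:
\[
N_s(w)^2\le\frac CsP_{(1-\eta)s}|\nabla P_{\eta s}w|^2\le\frac{C(\eta)}{s^2}P_{(1-\eta/2)s}\big((P_{\eta s/2}w)^2\big).
\]
Fix $z$ with $P_s|w|(z)=o(s)$, and for $z'\in\X$ let $b:=\sfd(z,z')+\sqrt s$. Use the Harnack inequality between the times $\eta s/2$ and $2b^2$ if $b\le1$, and the boundedness of $w$ otherwise. We obtain
\[
|P_{\eta s/2}w|(z')\le C(\eta)\,\omega(b)\,s\,(b/\sqrt s)^{N+2},
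\]
where $\omega$ is bounded and $\omega(0^+)=0$. The Gaussian upper bound then gives $N_s(w)(z)\to0$. Hence $N_s(f)^2\to(1-\eta)\sQ(h)$ a.e.\ on $\cT$ along a sequence, which by a diagonal argument serves all rational $\eta$. This proves \eqref{eq:liminf}.
\end{proof}

\begin{corollary}\label{cor:n}
For a.e.\ $(x,y)$,
\begin{gather}
\liminf_{t\to0^+}t^{-n}j(t)\ge\exp\Big(2\int_0^1V\,\di t-2V(0)+\frac K6\ell^2\Big)>0,\label{eq:tight}\\
(\log j)'(1)\le n+\int_0^1\min\{2\ell|Z|(\gamma_t),N\}\,\di t+|K|\ell^2 .\label{eq:lapn}
\end{gather}
\end{corollary}

\begin{proof}
Let $b:=(\log j)'-n/t$. From \eqref{eq:riccati} and
\[
|A|^2\ge\frac1n\Big(\frac nt+b+V'\Big)^2\ge\frac n{t^2}+\frac{2(b+V')}t
\]
we get $(t^2b)'\le-2tV'-t^2(V')^2/(N-n)-K\ell^2t^2$. The Laplacian comparison gives $\limsup_{t\to0}t^2b\le0$. Hence
\[
t^2b(t)\le\int_0^t\Big(-2sV'-\frac{s^2(V')^2}{N-n}-K\ell^2s^2\Big)\,\di s .
\]
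For $t=1$ this implies \eqref{eq:lapn}. To get \eqref{eq:tight}, drop the term with $(V')^2$, divide by $t^2$ and integrate over $(\tau,1)$. The left side becomes $-\log(\tau^{-n}j(\tau))$. As $\tau\to0$, the right side tends to $-2\int_0^1(1-s)V'\,\di s-K\ell^2/6$.
\end{proof}

\subsection{The distance at small scales}

The next lemma is the core of the paper. The competitor $\sigma$ in it is an arbitrary segment.

\begin{lemma}\label{lem:core}
Let $(E,u)$ be a chart and $\kappa:=1/(64N)$. There are $C,r_*>0$ such that for $z\in E$ and $r<r_*$ there is a Borel set $\cB(z,r)\subset B_r(z)^2$ with
\[
\mm^2(\cB(z,r))\le Cr^{2n+\kappa}
\]
and with the following property. Let $(x,y)\in B_r(z)^2\setminus\cB(z,r)$ and $\gamma=\gamma^{xy}$. Then $|\cJ(x,y)-1|\le Cr^\kappa$. Moreover, every segment $\sigma:[0,2]\to\X$ with $\sigma_0=x$ and $\sigma_1\in B_r(z)$ satisfies
\begin{gather}
\sfd(\sigma_1,y)\le C|u(\sigma_1)-u(y)|,\label{eq:core1}\\
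\big|2\big(u(\sigma_{1/2})-u(\gamma_{1/2})\big)-\big(u(\sigma_1)-u(y)\big)\big|\le Cr^\kappa|u(\sigma_1)-u(y)| .\label{eq:core2}
\end{gather}
\end{lemma}

\begin{proof}
Replace $\sfd$ by $\sfd/r$, $\mm$ by $\mm/\mm(B_r(z))$, and $u$ by $r^{-1}\sg(z)^{-1/2}(u-u(z))$. The curvature bound becomes $Kr^2$, and $u$ is $C$-Lipschitz. We write $B_R:=B_R(z)$.

\emph{Step 1: comparison with the Euclidean cost.} In this step the estimates hold for every fixed $R$, with $C$ depending on $R$. The properties of charts and the Poincar\'e inequality give
\[
\int_{B_R}\big(|\sg-I|+|\Hess u|+|\Delta u|\big)\,\di\mm\le Cr .
\]
Where $|\sg-I|\le\frac12$, Proposition \ref{prop:drift} gives $|Z|\le C(|\Delta u|+|\Hess u|)$. Hence $\int_{B_R}\min\{|Z|,1\}\le Cr$. Define
\[
F(x,y):=c(x,y)-\tfrac12|u(x)-u(y)|^2 .
\]
On $B_R^2$ this function is bounded and $C$-Lipschitz. By \eqref{eq:GT} and \eqref{eq:seg}, $\int_{B_R^2}|F|\le Cr$.

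The Laplacian in $y$ of $\frac12|u(x)-u(y)|^2$ is $\tr\sg(y)+(u(y)-u(x))\cdot\Delta u(y)$, which is within $Cr$ of $n$ in $L^1(B_R^2)$. The singular part of $\bD c_x$ is nonpositive, and its density is bounded by \eqref{eq:lapn}. The same holds in the variable $x$. So, by \eqref{eq:seg}, the positive part of $\bD F$ has mass at most $Cr$ on $B_R^2$. Testing $\bD F$ with a good cut-off function $\chi$ on $\X\times\X$, and then with $\chi^2F$, we deduce
\[
|\bD F|(B_R^2)+\int_{B_R^2}|\nabla F|^2\le Cr .
\]

\emph{Step 2: the good pairs.} Take $\chi=1$ on $B_{200}^2$ and apply Lemma \ref{lem:trunc} to $\chi F$ on $\X\times\X$, with $\lambda=1$. By Step 1, $\|\mu\|\le Cr^{1/2}$. We get a $C$-Lipschitz function $h$ with
\[
\mm^2(\{h\ne\chi F\})\le Cr^{1/2},\qquad\|\Hess h\|_2\le Cr^{1/4}.
\]
Let $U(x,y):=(u(x),u(y))$, cut off outside $B_{200}^2$, and let $\eps:=r^{1/8}$. Let $\cG\subset B_{20}^2$ consist of the points that satisfy the following conditions:
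\begin{itemize}
\item they lie in the set $G$ of Lemma \ref{lem:taylor} for $h$, $U$, $r_0=10$ and $\eps$;
\item $c$ and $U$ are differentiable there, and the Gram matrix of $U$ is within $\eps$ of $I$;
\item $h=F$ and $\di h=\di F$ there.
\end{itemize}
By the maximal inequality, $\mm^2(B_{20}^2\setminus\cG)\le Cr^{1/8}$ for small $r$.

Write $\di_xc=p(x,y)\cdot\di u_x$. The first $n$ components of $\xi$ are $p(x,y)-u(x)+u(y)$. So for $(x,y),(x,y')\in\cG$ close to each other, \eqref{eq:taylor} gives
\[
|p(x,y')-p(x,y)+u(y')-u(y)|\le C\eps\,\sfd(y,y').
\]
Differentiating at density points of the sections $\cG_x:=\{y:(x,y)\in\cG\}$, we find $|\cJ-1|\le C\eps$ a.e.\ on $\cG$. We discard the exceptional null set.

Let $\cG^*$ be the set of $(x,y)\in\cG\cap B_2^2$ such that, for all $\varrho\le10$, the complement of $\cG$ has relative measure at most $r^{1/16}$ in $B_\varrho(x)\times B_\varrho(y)$, and the complement of $\cG_x$ has relative measure at most $r^{1/16}$ in $B_\varrho(y)$. By the maximal inequality on $\X\times\X$ and on $\X$, we have $\mm^2(B_2^2\setminus\cG^*)\le Cr^{1/16}$.

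Let $\cB(z,r)$ consist of the pairs in $B_1^2$ for which $\gamma$ is not unique, or one of $(x,y)$, $(x,\gamma_{1/2})$, $(\gamma_{1/2},y)$ is not in $\cG^*$. By \eqref{eq:j} it has measure at most $Cr^{1/16}$, which is the required bound after scaling back.

\emph{Step 3: an arbitrary competitor.} Fix $(x,y)\in B_1^2\setminus\cB(z,r)$ and $\sigma$ as in the statement. Put
\[
P:=(\gamma_{1/2},y),\qquad P':=(\sigma_{1/2},\sigma_1),\qquad\varrho:=\sfd(P,P')\le5 .
\]
We may assume $\varrho>0$. On $\X\times\X$ consider
\begin{align*}
e(a,b)&:=2c(x,a)+2c(a,b)-c(x,b)\ge0,\\
\sD(a,b)&:=2\big(u(a)-u(\gamma_{1/2})\big)-\big(u(b)-u(y)\big).
\end{align*}
The function $e$ vanishes at $P$ and $P'$, and
\[
e(a,b)=\tfrac12|2u(a)-u(x)-u(b)|^2+2F(x,a)+2F(a,b)-F(x,b).
\]
Call $Q=(a,b)$ \emph{admissible} if $(x,a)$, $(a,b)$ and $(x,b)$ lie in $\cG$. For such $Q$, expand the three terms containing $F$ around $P$ by \eqref{eq:taylor}. The part of the expansion that is linear in $U(Q)-U(P)$ vanishes, because $e$ is differentiable and minimal at $P$, and $\di U$ is invertible there. Hence
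\begin{equation}\label{eq:expand}
\big|e(Q)-\tfrac12|\sD(Q)|^2\big|\le C\eps\,\sfd^2(P,Q)\qquad\text{for admissible }Q\in B_{2\varrho}(P).
\end{equation}

We do not know that $P'$ is admissible, and here we use that $\sigma$ continues up to time $2$. By the triangle inequality,
\[
e(a,b)\le\hat e(a,b):=2c(x,a)+2c(a,b)+c(b,\sigma_2)-\tfrac12c(x,\sigma_2).
\]
The function $\hat e$ is nonnegative, vanishes at $P'$, and has Laplacian locally bounded above. With $\eta:=r^\kappa$, inequality \eqref{eq:mv} on $\X\times\X$ gives
\[
\fint_{B_{\eta\varrho}(P')}e\le C\eta^2\varrho^2 .
\]
The ball $B_{\eta\varrho}(P')$ has relative measure at least $\eta^{2N}/C=r^{1/32}/C$ in $B_{2\varrho}(\gamma_{1/2})\times B_{2\varrho}(y)$. By the definition of $\cG^*$, the non-admissible points have relative measure at most $3r^{1/16}$ in this product. So for small $r$ there is an admissible $Q\in B_{\eta\varrho}(P')$ with $e(Q)\le C\eta^2\varrho^2$. By \eqref{eq:expand},
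\[
|\sD(P')|\le|\sD(Q)|+C\eta\varrho\le C(\eta+\sqrt\eps)\varrho\le Cr^\kappa\varrho .
\]
Finally, \eqref{eq:bilip} gives $\varrho\le2|U(P')-U(P)|\le C\big(|\sD(P')|+|u(\sigma_1)-u(y)|\big)$. For small $r$ we can absorb $|\sD(P')|$, and \eqref{eq:core1} and \eqref{eq:core2} follow.
\end{proof}

Given a chart $(E,u)$ and $r<r_*$, take a maximal $r/2$-separated set $\{z_i\}\subset E$. It has at most $Cr^{-n}$ elements. So $\cB_r:=\bigcup_i\cB(z_i,r)$ satisfies
\begin{equation}\label{eq:Br}
\mm^2(\cB_r)\le Cr^{n+\kappa}.
\end{equation}
If $x\in E$, $\sfd(x,y)<r/2$ and $(x,y)\notin\cB_r$, then the conclusions of Lemma \ref{lem:core} hold for $(x,y)$ and every segment $\sigma:[0,2]\to\X$ from $x$ with $\sfd(x,\sigma_1)<r/2$.

\begin{proposition}\label{prop:unique}
For a.e.\ $(x,y)$ the following holds. We have $\cJ(x,\gamma_{2^{-k}})\to1$ as $k\to\infty$. Every segment $\sigma$ issuing from $x$ has an initial velocity. If this velocity is $\log_xy$, then $\sigma=\gamma$ near $t=0$.
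\end{proposition}

\begin{proof}
Fix a chart $(E,u)$ and integers $D,M$. Consider the pairs with $x\in E$, $\ell<D/2$ and $j(t)\ge t^n/M$ for all $t\le1$. By \eqref{eq:tight}, these sets exhaust almost all pairs.

Let $t=2^{-k}$. By \eqref{eq:Br}, the pairs of this kind with $(x,\gamma_t)\in\cB_{Dt}$ have measure at most $Mt^{-n}\mm^2(\cB_{Dt})\le C2^{-k\kappa}$. By the Borel--Cantelli lemma, a.e.\ pair satisfies $(x,\gamma_t)\notin\cB_{Dt}$ for all large $k$, and this for every large $D$. The first claim follows.

Let $\sigma$ be a segment from $x$. Choose $D$ larger than twice its speed, and put
\[
\delta_k:=2^k\big(u(\sigma_{2^{-k}})-u(\gamma_{2^{-k}})\big).
\]
For large $k$, apply \eqref{eq:core2} to $s\mapsto\sigma_{2^{-k}s}$. It gives $|\delta_{k+1}-\delta_k|\le C2^{-k\kappa}|\delta_k|$. Thus $\delta_k$ converges, and its limit is zero only if $\delta_k=0$ for all large $k$. Since $\gamma$ has a velocity, $2^k(u(\sigma_{2^{-k}})-u(x))$ converges. As blow-ups of $\sigma$ are straight, $\sigma$ has velocity $\log_xy+\lim\delta_k$. If the limit is zero, then \eqref{eq:core1} gives $\sigma_{2^{-k}}=\gamma_{2^{-k}}$ for large $k$, and so the two segments agree on $[0,2^{-k}]$.
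\end{proof}

\section{Proof of the main results}

\begin{lemma}\label{lem:nondeg}
We have $\cJ>0$ a.e. For each $t\in(0,1)$ the map $(x,y)\mapsto\gamma^{xy}_t$ is of Lusin class $C^1$. Its partial differential $Y(t):=\partial_y\gamma_t$ is a.e.\ invertible, and at $z=\gamma_t$
\begin{equation}\label{eq:cxz}
c_{xz}\,Y(t)=t\,c_{xy}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $t$. For a.e.\ $(x,y)$ the point $z=\gamma_t$ satisfies
\begin{equation}\label{eq:foc}
\di_xc(x,z)=t\,\di_xc(x,y).
\end{equation}
On the pieces of $c$, both sides are given by $C^1$ functions of the coordinates. Consider the set of pairs where $\cJ(x,\gamma_t)>0$. By the inverse function theorem, \eqref{eq:foc} shows that $\gamma_t$ is of Lusin class $C^1$ on this set. Differentiating \eqref{eq:foc} in $y$ gives \eqref{eq:cxz} there. The pairs where $Y(t)$ is singular are sent by $(x,y)\mapsto(x,\gamma_t)$ to a null set, by the area formula. So they form a null set by Lemma \ref{lem:null}.

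Hence $\cJ(x,y)>0$ a.e.\ on $\{\cJ(x,\gamma_t)>0\}$. By Proposition \ref{prop:unique}, these sets with $t=2^{-k}$ cover almost all pairs. Thus $\cJ>0$ a.e., and the argument applies to a.e.\ pair for every $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Let $\cP$ be a symmetric Borel set of full measure made of pairs of distinct points with the following properties: they lie in a piece of $c$ and are points of differentiability of $c$, the determinant $\cJ$ is positive, the segment extends at both ends, and Proposition \ref{prop:unique} holds. By that proposition and non-branching, the map $\log:(x,y)\mapsto\log_xy$ is injective on $\cP$. Let $\cD\subset T\X$ be its image.

On a piece where $c=\phi(u(x),u'(y))$, this map reads $(u,u')\mapsto(u,-\partial_u\phi)$ in cotangent coordinates. We may assume that this holds at every point of $\cP$. The area formula gives
\begin{equation}\label{eq:push}
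\log_\#\Omega=\Li|_{\cD},\qquad\Omega:=\cJ\,\vol\otimes\vol .
\end{equation}
The measure $\Omega$ has the same null sets as $\mm^2$, and it is symmetric by \eqref{eq:sym}.

\emph{Existence and uniqueness.} Let $(E,u)$ be a chart. On $E$ the density $\theta$ is bounded above and below, and $\vol(E\cap B_r(x))/(\omega_nr^n)\to1$ for a.e.\ $x\in E$. Outside $\cB_{2r}$, pairs in $E\times E$ at distance less than $r$ have $\cJ\ge1-Cr^\kappa$. By \eqref{eq:Br}, \eqref{eq:push} and Fatou's lemma,
\[
\Li\big(\cD\cap\{x\in E,\ |v|<r\}\big)\ge(1-o(1))\,\omega_nr^n\,\vol(E)\qquad\text{as }r\to0 .
\]
So $\cD$ fills the set $\{x\in E,\ |v|<r\}$ up to a fraction $o(1)$ of its measure. By scaling, a.e.\ $v\in T\X$ satisfies $v/k\in\cD$ for infinitely many integers $k$.

For such $v$ write $v=k\log_xy$ with $(x,y)\in\cP$. The curve $t\mapsto\gamma^{xy}_{kt}$ extends to a maximal geodesic $\gamma_v$ on an open interval containing $0$, with velocity $v$ at $0$. Any other geodesic with this velocity agrees with it for small $t>0$ by Proposition \ref{prop:unique}, and then everywhere by non-branching.

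\emph{Short times.} Fix $\delta>0$. For $v=\delta^{-1}\log_xy$ with $(x,y)\in\cP$ we have $\gamma_v(t)=\gamma^{xy}_{t/\delta}$ and $\Phi_\delta(v)=-\delta^{-1}\log_yx$. By \eqref{eq:push} and the symmetry of $\Omega$, the map $\Phi_\delta$ is injective and measure preserving on $\delta^{-1}\cD$.

We claim that a.e.\ $v$ for which $\gamma_v$ is defined and minimizing on $[0,\delta]$ belongs to $\delta^{-1}\cD$. If $v$ does not, then $(\gamma_v(0),\gamma_v(\delta))\notin\cP$. By Lemma \ref{lem:null}, for each $k>1/\delta$ the pair $(\gamma_v(0),\gamma_v(1/k))$ then lies in a null set $\mathcal N_k$ that does not depend on $v$. For a.e.\ $v$ and infinitely many $k$, this pair is in $\cP$ and has logarithm $v/k$. So the exceptional vectors lie, up to a null set, in $\bigcup_kk\log(\mathcal N_k\cap\cP)$, which is null by \eqref{eq:push}.

\emph{Arbitrary times.} Let $t>0$ and $\delta:=2^{-k}t$. Let $S_k$ be the set of $v$ with $t\in I_v$ such that $\gamma_v$ is minimizing on each interval $[i\delta,(i+1)\delta]\subset[0,t]$. These sets increase to $\{t\in I_v\}$. By the claim and induction on $i$, for a.e.\ $v\in S_k$ the velocities $v_i:=\dot\gamma_v(i\delta)$ exist, the curve $\gamma_v(i\delta+\cdot)$ is the only maximal geodesic with velocity $v_i$, and $v_i\in\delta^{-1}\cD$ for $i<2^k$. At each step we use that $\Phi_\delta$ preserves the measure on $\delta^{-1}\cD$, so that null sets are avoided.

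Thus $\Phi_t$ is an iterate of $\Phi_\delta$ on $S_k$. It is therefore injective and measure preserving on $\{t\in I_v\}$, up to a null set. The symmetry $v\mapsto-v$ gives the same for $\Phi_{-t}$, and the two maps are inverse to each other by uniqueness.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:bishop} and \ref{cor:vel}]
Corollary \ref{cor:vel} is contained in Proposition \ref{prop:unique}. By the area formula, $j(t)=|\det Y(t)|\,\theta(\gamma_t)/\theta(y)$. So \eqref{eq:cxz} gives
\[
\cJ(x,y)=\cJ(x,\gamma_t)\,\frac{j(t)}{t^n}\,\frac{\theta(y)}{\theta(\gamma_t)} .
\]
Let $t=2^{-k}\to0$. Then $\cJ(x,\gamma_t)\to1$, and $\theta(\gamma_t)\to\theta(x)$ by \eqref{eq:unif} with $x$ and $y$ exchanged. By \eqref{eq:tight},
\begin{equation}\label{eq:Jlow}
\cJ(x,y)\ge\theta(x)\theta(y)\exp\Big(2\int_0^1V\,\di t+\frac K6\ell^2\Big)\qquad\text{a.e.}
\end{equation}
For a.e.\ $x$, the integral $\int_{B_r(x)}\cJ(x,\cdot)\,\di\vol$ is the Lebesgue measure of $\{v\in\cD\cap T_x\X:|v|<r\}$. It is thus at most $\omega_nr^n$.
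\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complete}]
We follow the counting argument of \cite{KLP}. Recall that $\partial\X$ is the closure of the set of points having a half-space as a tangent cone. The theorem of \cite{BMS} states that, for every compact $\mathcal K\subset\X\setminus\partial\X$,
\[
\int_{\mathcal K}\Big|1-\frac{\haus^n(B_r(x))}{\omega_nr^n}\Big|\,\di\haus^n(x)=o(r)\qquad\text{as }r\to0 .
\]
Here $\theta=1$ a.e., so \eqref{eq:Jlow} reads $\cJ\ge e^{K\ell^2/6}$. Put $T(v):=\sup I_v$ and
\[
W_r:=\{v\in T_x\X:\ x\in\mathcal K,\ |v|<1,\ T(v)\le r\}.
\]
If $v\in W_r$, then $2rv\notin\cD$. By \eqref{eq:push},
\[
\Li(W_r)\le\int_{\mathcal K}\Big(\omega_n-e^{-|K|r^2}\frac{\haus^n(B_{2r}(x))}{(2r)^n}\Big)\,\di\haus^n(x)=o(r).
\]
Let $S$ be the set of $v$ with $|v|<1$ and $T(v)\le L$ whose geodesic ends in a given compact subset of the interior of $\mathcal K$. For small $r$, the map $\Phi_{ir}$ sends $S\cap\{ir<T\le(i+1)r\}$ into $W_r$, injectively and preserving the measure. Hence $\Li(S)\le(L/r+1)\,o(r)$, so $\Li(S)=0$. Exhausting $\X\setminus\partial\X$, letting $L\to\infty$ and rescaling $v$ concludes the proof.
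\end{proof}

For Theorem \ref{thm:jacobi} we first compute the variation of $Y$. Related computations for flows on non-collapsed spaces are in \cite{BDS,CGP}.

\begin{lemma}\label{lem:first}
Let $f\in\cF$. For a.e.\ $(x,y)$ the function $G:=Y^*Y$ agrees a.e.\ with a continuous, positive definite $W^{1,2}_{loc}(0,1)$ function, and for all $\xi\in T_y\X$
\begin{equation}\label{eq:first}
G'=2Y^*AY,\qquad\langle\nabla f,Y\xi\rangle'=\Hess f(\dot\gamma,Y\xi)+\langle\nabla f,AY\xi\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Fix a generic $x$, a time $t_0\in(0,1)$, a set $\cT$ as in \eqref{eq:T} and $h$ as in Lemma \ref{lem:calib}. The function $\tilde h:=\frac12h^2+Lh\in\cF$ differs from $c_x$ by a constant on $\cT$. Let $F$ be the set of $y$ in a chart $(E,u)$ such that $\gamma^{xy}([t_0,1])\subset\cT$. For a.e.\ $y\in F$ and a.e.\ $t\in[t_0,1]$ we have $\dot\gamma_t=t^{-1}\nabla\tilde h$ and $A=t^{-1}\Hess\tilde h$.

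Equip $F\times\{|\xi|\le1\}$ with the product of $\mm$ and the Lebesgue measure. Let $\eps\to0$ along the sequence in \eqref{eq:unif}. Outside a set of measure $o(1)$ there is $y'\in F$ with $u(y')=u(y)+\eps\xi$. Put
\[
\sigma:=\gamma^{xy'},\qquad\lambda_\eps(t):=\log\frac{\sfd(\gamma_t,\sigma_t)}\eps ,
\]
and let $\nu_\eps(t)$ be the unit vector at $\gamma_t$ pointing to $\sigma_t$. By non-branching, $\lambda_\eps$ is Lipschitz on $[t_0,1]$. By \eqref{eq:j}, the law of $(\gamma_t,\sigma_t)$ is at most $C\eps^{-n}\mm^2$. In particular $\lambda_\eps'=t^{-1}k_{\tilde h}(\gamma_t,\sigma_t)$ a.e.

For $M>1$ let $F_M$ be the set of $y\in F$ with $\sv_\eps(\gamma_t)\le M\eps^n$ for all $t\in[t_0,1]$ and all $\eps$ in the sequence. By \eqref{eq:unif}, these sets exhaust almost all of $F$. On the event $\{y\in F_M,\ \lambda_\eps(t)<\log M\}$ the law of $(\gamma_t,\sigma_t)$ is at most $C(M)\,\MM_{M\eps}$. So Lemma \ref{lem:short} gives
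\[
\int_{t_0}^11_{\{\lambda_\eps<\log M\}}\big|\lambda_\eps'-A(\nu_\eps,\nu_\eps)\big|\,\di t\to0\qquad\text{in measure on }\{y\in F_M\}.
\]
We have $\lambda_\eps(1)\le C$. Hence, where $C+\int_{t_0}^1|A|\,\di t+1<\log M$ and the last integral is less than $1$, the function $\lambda_\eps$ never reaches $\log M$. Letting $M\to\infty$, we conclude that $\sup_t\lambda_\eps$ is bounded above in measure and that
\begin{equation}\label{eq:lam}
\int_{t_0}^1|\lambda_\eps'-A(\nu_\eps,\nu_\eps)|\,\di t\to0\qquad\text{in measure}.
\end{equation}

By Lemma \ref{lem:nondeg}, $\lambda_\eps\to\log|Y\xi|$ in measure in $(y,\xi,t)$. Applying Lemma \ref{lem:short} to the coordinates of the charts gives also $\nu_\eps\to Y\xi/|Y\xi|$ in measure. Since $|A(\nu_\eps,\nu_\eps)|\le|A|\in L^2(t_0,1)$, we can pass to the limit in \eqref{eq:lam} along a subsequence:
\[
(\log|Y\xi|)'=\frac{A(Y\xi,Y\xi)}{|Y\xi|^2}\qquad\text{for a.e.\ }(y,\xi).
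\]
This proves the claims on $G$.

Finally let $\psi:=\langle\nabla f,\nabla\tilde h\rangle\in H^{1,2}$. Then
\[
\Big(\frac{f(\sigma_t)-f(\gamma_t)}\eps\Big)'=\frac{\psi(\sigma_t)-\psi(\gamma_t)}{t\eps}.
\]
By Lemma \ref{lem:short} and the bound on $\sup_t\lambda_\eps$, the right side converges in $L^1(t_0,1)$, in measure with respect to $(y,\xi)$, to $t^{-1}\di\psi(Y\xi)$. The Leibniz rule for $\di\psi$ gives the second formula in \eqref{eq:first}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jacobi}]
\emph{The frame.} Let $\tilde Y(t):T_y\X\to\R^n$ solve the linear equation $\tilde Y'=\frac12\tilde YG^{-1}G'$, with $\tilde Y^*\tilde Y=G$ at $t=\frac12$. Both $\tilde Y^*\tilde Y$ and $G$ solve the linear equation $X'=\frac12(G'G^{-1}X+XG^{-1}G')$, so they coincide. Thus $\tau_t:=\tilde YY^{-1}$ is an isometry.

From now on we identify $T_{\gamma_t}\X$ with $\R^n$ through $\tau_t$. Then \eqref{eq:first} gives
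\[
Y\in W^{1,2}_{loc},\qquad Y'=AY,\qquad(\nabla f)'=\Hess f(\dot\gamma,\cdot),
\]
and item 1 is proved. Define $R:=-A'-A^2\in W^{-1,2}_{loc}$. Then $Y''+RY=0$.

\emph{Variations of the other endpoint.} Put $\bar Y:=\partial_x\gamma_t$ and $\bar A:=-(1-t)^{-1}\Hess c_y(\gamma_t)$. By time reversal, $\bar Y$ is invertible, $\bar A\in L^2_{loc}$ and $(\bar Y^*\bar Y)'=2\bar Y^*\bar A\bar Y$. We must show that $\bar Y'=\bar A\bar Y$ in the frame just constructed. The function
\[
e_t(z):=\frac{c(x,z)}t+\frac{c(z,y)}{1-t}-c(x,y)\ge0
\]
vanishes at $\gamma_t$. So its differential vanishes there, and by \eqref{eq:hesscoord} its second derivative in coordinates is $A-\bar A$. Differentiating $\di e_t(\gamma_t)=0$ with respect to $x$ gives $(A-\bar A)\bar Y=-t^{-1}c_{zx}$. Together with \eqref{eq:cxz}, this yields
\begin{equation}\label{eq:wron}
Y^*(A-\bar A)\bar Y=-c_{yx}=:\sW,
\end{equation}
which is invertible and independent of $t$. Hence $\sH:=Y^*(A-\bar A)Y$ is positive definite, and $\bar Y=Y\sH^{-1}\sW$. Taking determinants, we see that $\log\det\sH$ is locally absolutely continuous, with
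\begin{equation}\label{eq:trace}
(\log\det\sH)'=\tr(A-\bar A)=\tr(G^{-1}\sH).
\end{equation}

For a.e.\ $y'$, a direct computation along $\sigma=\gamma^{xy'}$ gives
\[
\frac{\di}{\di t}e_t(\sigma_t)=\frac12\Big|\dot\sigma_t+\frac{\nabla c_y(\sigma_t)}{1-t}\Big|^2=\frac12|\nabla e_t|^2(\sigma_t).
\]
Take $u(y')=u(y)+\eps\xi$. For a.e.\ $t$, the map $y'\mapsto\sigma_t$ agrees with a $C^1$ local diffeomorphism on a set having density one at $y$. Also, $e_t$ agrees with a $C^2$ function on a set having density one at $\gamma_t$. Therefore, in measure with respect to $(\xi,t)$,
\[
\eps^{-2}e_t(\sigma_t)\to\tfrac12\langle\sH\xi,\xi\rangle,\qquad\eps^{-2}|\nabla e_t|^2(\sigma_t)\to|(A-\bar A)Y\xi|^2=\langle\sH G^{-1}\sH\xi,\xi\rangle .
\]
By Fatou's lemma, $\mu:=\sH'-\sH G^{-1}\sH$ is a nonnegative matrix-valued measure. In particular $\sH$ is monotone, and it has no jumps because $\log\det\sH$ is continuous. The chain rule and \eqref{eq:trace} give $\tr(\sH^{-1}\mu)=0$. Hence $\mu=0$, that is,
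\[
(\sH^{-1})'=-G^{-1}.
\]
Using \eqref{eq:wron} we get $\bar Y'=A\bar Y-(Y^*)^{-1}\sW=\bar A\bar Y$.

Moreover $B:=A-\bar A=(Y^*)^{-1}\sH Y^{-1}$ is in $W^{1,2}_{loc}$ and satisfies $B'=B^2-AB-BA=\bar A^2-A^2$. This says that $R=-\bar A'-\bar A^2$, so $\bar Y''+R\bar Y=0$.

By \eqref{eq:wron}, the fields $Y\xi+\bar Y\bar\xi$ form a space of dimension $2n$. Conversely, if $J=Ya$ is a $W^{1,2}_{loc}$ solution of $J''+RJ=0$, then $Ga'=Y^*(J'-AJ)$ has zero derivative. So the space of solutions has dimension at most $2n$, and item 2 is proved.

\emph{The curvature bound.} We have $\tr R=-(\tr A)'-|A|^2$, and \eqref{eq:riccati} becomes exactly \eqref{eq:BE}. If the space is $\RCD(K,n)$, then \eqref{eq:BE} holds for every rational $N>n$, while $R$ and $V$ do not depend on $N$. Letting $N\to n$ gives $V'=0$ and $\tr R\ge K\ell^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:DPG}]
By Theorem \ref{thm:jacobi}, $V$ is constant along almost every segment. By Proposition \ref{prop:riccati} this gives $\theta(x)=\theta(y)$ for a.e.\ $(x,y)$, so $\mm$ is a constant multiple of $\vol$. The Bishop--Gromov inequality implies $\haus^N\ll\mm$, and hence $\vol=\haus^N$.
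\end{proof}

\end{document}
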